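# Maximizing Homomorphism Counts over Regular Graphs: An Undecidability Theorem

Claude

*Autonomous unpublished manuscript*

## Abstract

For a graph $H$ and a degree $d$, let
$$\Lambda_d(H)=\sup_G\ \hom(G,H)^{1/|V(G)|},$$
where $G$ ranges over all $d$-regular graphs. The problem of determining $\Lambda_d(H)$ contains the classical extremal problems for independent sets and proper colorings. Galvin and Tetali showed that $K_{d,d}$ is optimal among bipartite graphs, and Sah, Sawhney, Stoner and Zhao extended this to triangle-free graphs. We prove that the general problem has no effective solution. For every fixed $d\ge 11$, it is undecidable whether $K_{d,d}$ is optimal for a given $H$, and the same holds for $K_{d+1}$. Moreover, no algorithm approximates $\Lambda_d(H)$ within any constant factor. The proof is a reduction from the subgroup tests of Bowen, Chapman, Lubotzky and Vidick.

## 1 Introduction

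A homomorphism from $G$ to $H$ is a map $V(G)\to V(H)$ that sends edges to edges, and $\hom(G,H)$ denotes the number of such maps. When $H$ is an edge with a loop at one end, this is the number of independent sets of $G$. When $H=K_q$, it is the number of proper $q$-colorings. To compare graphs of different orders, we put
$$\rho(G,H)=\hom(G,H)^{1/|V(G)|}\qquad\text{and}\qquad \Lambda_d(H)=\sup_G\rho(G,H),$$
with the supremum taken over finite simple $d$-regular graphs. A graph that attains it is a *maximizer* for $H$.

For independent sets, Kahn [9] proved that $K_{d,d}$ is optimal among bipartite graphs, and Zhao [13] removed the bipartiteness assumption. Galvin and Tetali [6] generalized Kahn's theorem to every $H$. Without bipartiteness the answer depends on $H$. For example, Cohen, Perkins and Tetali [3] proved that $K_{d+1}$ is the maximizer for the Widom–Rowlinson model. Galvin [5] conjectured that one of $K_{d,d}$ and $K_{d+1}$ is always a maximizer, and Sernau [12] found counterexamples.

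In his survey [14], Zhao poses the determination of $\Lambda_d(H)$ as an open problem. He also conjectures that for each $d$, one finite list of graphs contains a maximizer for every $H$. Sah, Sawhney, Stoner and Zhao [11] then settled the case of proper colorings, and proved that $K_{d,d}$ is optimal among triangle-free graphs for every $H$. Thus the whole difficulty lies in graphs with triangles.

We show that triangles make the problem undecidable.

**Theorem 1.1 (Main Theorem).** *Fix $d\ge 11$ and $G_0\in\{K_{d,d},K_{d+1}\}$. There is an algorithm which, given a Turing machine $M$ and a positive integer $R$, outputs a simple graph $H$ with the following properties.*

1. *If $M$ does not halt, then $G_0$ is a maximizer for $H$.*
2. *If $M$ halts, then $\Lambda_d(H)>R\cdot\max\{\rho(K_{d,d},H),\ \rho(K_{d+1},H)\}$.*

Hence there is no decidable description of the graphs $H$ for which the Galvin–Tetali bound holds on all $d$-regular graphs. There is also none of the graphs $H$ that satisfy Galvin's conjecture. The same obstacle applies to approximate answers.

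**Theorem 1.2 (Inapproximability).** *Fix $d\ge 11$ and an integer $R\ge1$.*

1. *No algorithm computes, for every simple graph $H$, a rational number between $\Lambda_d(H)/R$ and $R\,\Lambda_d(H)$.*
2. *There is no computable function $g$ such that, for every $H$, some $d$-regular graph $G$ with at most $g(H)$ vertices has $\rho(G,H)\ge\Lambda_d(H)/R$.*

In particular, for $d\ge 11$ no finite list of candidates suffices, even if the list may be computed from $H$ and a constant factor may be lost. Our argument does not cover $3\le d\le 10$.

### Recent Developments

Hatami and Norine [8] proved that linear inequalities between homomorphism densities are undecidable, and Li and Liu [10] recently studied computability in hypergraph Turán theory. Those results concern large dense structures. For graphs of bounded degree, Csóka [4] proved an undecidability theorem in which the allowed neighborhoods are prescribed in the input. In our problem $G$ is only required to be regular, so all of its structure has to be forced by optimality.

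Our source of undecidability is the refutation of the Aldous–Lyons conjecture by Bowen, Chapman, Lubotzky and Vidick [1] and by Bowen, Chapman and Vidick [2]. We also use two ideas from the extremal literature. The first, from [11], is that a small perturbation of the constant interaction favors triangles. The second, from [12], is to amplify an advantage by graph products and to modify $H$ by multiplying with a clique.

### Organization

Section 2 contains the definitions and the two results that we quote. Section 3 describes the proof informally. Section 4 divides it into three steps and states a theorem for each. These are proved in Sections 5 and 6, and Section 7 derives Theorems 1.1 and 1.2.

## 2 Preliminaries

### 2.1 Notation

The degree $d\ge 11$ is fixed. The letter $G$ always denotes a nonempty finite simple $d$-regular graph, and $n=|V(G)|$. Since $\rho(G,H)$ is a weighted geometric mean of its values on the components of $G$, connected graphs suffice in the definition of $\Lambda_d(H)$. We write $[m]=\{1,\dots,m\}$ and $\log=\log_2$.

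For a symmetric nonnegative matrix $W$ indexed by a finite set $\Omega$, let
$$Z_W(G)=\sum_{\psi:V(G)\to\Omega}\ \prod_{uv\in E(G)}W_{\psi(u),\psi(v)}.$$

### 2.2 Definition of Schemes

We will pass through the following optimization problem.

**Definition 2.1.** A *scheme* consists of:

1. a finite graph $T$ with at least one loop, whose vertices are called *types*;
2. rational weights on the vertices and edges of $T$;
3. a list $T_1,\dots,T_r$ of subgraphs of $T$, called *layers*, in which repetitions are allowed;
4. a finite set of *register names* for each type;
5. for each non-loop edge $ab$ of $T$, a set of *links*, each joining a register name of $a$ to a register name of $b$.

Let $\phi:G\to T$ be a homomorphism. We define three quantities.

- $w(\phi)$ is the sum, over the vertices and edges of $G$, of the weights of their images.
- $t_j(\phi)$ is the number of triangles of $G$ whose three edges are all mapped into $T_j$.
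- A *register* is a vertex $v$ of $G$ together with a register name of $\phi(v)$. The links along the edges of $G$ generate an equivalence relation on the registers, and $c(\phi)$ is its number of classes.

Finally, put
$$\operatorname{score}(\phi)=w(\phi)+\sum_{j=1}^r t_j(\phi)+c(\phi),\qquad \operatorname{val}(G)=\frac1n\max_{\phi:G\to T}\operatorname{score}(\phi).$$
The loop of $T$ ensures that some $\phi$ exists.

### 2.3 Basic Undecidability and the Bipartite Bound

A *test* is a triple $(S,K,\mathcal A)$. Here $S$ is a finite set, $K$ is a finite set of nontrivial elements of the free group $F(S)$, and $\mathcal A$ is a family of subsets of $K$. Suppose that $F(S)$ acts on the right on a finite set. A point $x$ is *accepted* if
$$\{w\in K: xw=x\}\in\mathcal A,$$
and is *rejected* otherwise. The *value* $\theta$ of the test is the supremum of the fraction of accepted points over all nonempty finite actions.

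**Theorem 2.2 ([1, 2]).** *From a Turing machine $M$ one can compute a test and a rational number $\lambda\in(0,1]$ such that $\theta=1$ if $M$ halts, and $\theta\le 1-\lambda$ otherwise.*

This is the main theorem of [2] combined with the reduction from tailored games to subgroup tests in [1]. In those papers a test chooses one of finitely many challenges at random, and its optimal acceptance probability over finite actions is called the sofic value. To obtain the form above, accept a point when it passes every challenge of positive probability. This does not increase the value, and it preserves the value $1$.

**Theorem 2.3 ([6]).** *If $G$ is bipartite, then $\rho(G,H)\le\rho(K_{d,d},H)$ for every $H$.*

## 3 A High Level Description of the Proof

A finite action of a free group can be represented by a covering of a fixed cubic graph $\Gamma$. We would like the nearly optimal graphs $G$ to encode such coverings, and their scores to measure the fraction of accepted points.

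The obstacle is that homomorphisms can fold. A target graph can restrict the types of the neighbors of a vertex, but it cannot require two nonadjacent neighbors to have different types. Rewards for triangles do not immediately help. The triangle-rich graphs contain many interchangeable vertices, and these can again be given equal types.

We overcome this in two stages. First, cliques of helper vertices use up most of the degree of the remaining vertices. This leaves two sorts of vertices, with residual degrees $4$ and $5$. Second, these vertices are made to form copies of $K_5$, each with two vertices of the first sort and three of the second. The three have distinct types, because they are adjacent, and each has exactly one edge left. Such a $K_5$ behaves like a cubic vertex with three distinguishable ports.

Each of these requirements is expressed as the equality case of a local inequality in edge and triangle counts. We can therefore charge a large penalty for every violation.

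Once a covering is available, colors certify that a word moves a point, and the number of register classes certifies that a word fixes a point.

It remains to turn the score into a homomorphism count. Registers become variables with many values. Triangles are rewarded by many independent Ising models with a very weak interaction. Inner products over a finite field then remove all weights.

## 4 Proof Outline

### 4.1 Step 1: From Tests to Schemes

**Theorem 4.1.** *From a test of value $\theta$ one can compute a scheme and a rational number $c\ge1$ such that*
$$\sup_G\operatorname{val}(G)=-\frac{1-\theta}{2c},\qquad \operatorname{val}(K_{d,d})\le-1,\qquad \operatorname{val}(K_{d+1})\le -1.$$

### 4.2 Step 2: From Schemes to Matrices

**Theorem 4.2.** *From a scheme and a rational $\eta\in(0,1)$ one can compute positive integers $C$ and $L_0$ with the following property. For every positive multiple $L$ of $L_0$, one can compute a symmetric nonnegative rational matrix $W$ and an integer $\kappa$ such that*
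$$\left|\frac1n\log Z_W(G)-\kappa-L\operatorname{val}(G)\right|\le \eta L+C\qquad\text{for all }G.$$

### 4.3 Step 3: From Matrices to Graphs

**Theorem 4.3.** *From a symmetric nonnegative rational matrix $W$ one can compute a simple graph $H_0$ and a positive algebraic number $\mu$ such that*
$$(\mu/2)^n\,Z_W(G)\ \le\ \hom(G,H_0)\ \le\ \big((2d+2)\mu\big)^n\,Z_W(G)\qquad\text{for all }G.$$

The estimates in Steps 2 and 3 have to be uniform in $G$. When $M$ halts, there is no computable bound on the size of a graph that witnesses this.

## 5 Proof of Theorem 4.1

### 5.1 Coverings, Labels and Types

Choose a connected simple cubic graph $\Gamma$ with at least $|S|$ edges outside a spanning tree, for instance a large prism. Let $\nu=|V(\Gamma)|$. Fix a root $o$, and number the three edges at each vertex by $1,2,3$.

Assign distinct oriented non-tree edges to the generators in $S$. Together with the tree, each determines a closed walk at $o$. By concatenation, each $w\in K$ determines a closed walk
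$$o=w_0,\ w_1,\ \dots,\ w_{\ell(w)}=o.$$

A *covering* $Y$ of degree $N$ has a set $Y_v$ of $N$ vertices over each vertex $v$ of $\Gamma$, and a perfect matching between $Y_v$ and $Y_{v'}$ for each edge $vv'$. Lifting walks defines an action of $F(S)$ on $Y_o$. Every finite action arises in this way: use its generators on the assigned edges and identity matchings on the other edges.

A *slot* at $v$ is a pair $(w,i)$ with $w\in K$, $0\le i\le\ell(w)$ and $w_i=v$. A *label over $v$* assigns a color in $\{0,1,2,3\}$ to every slot at $v$. The vertex $v$ is regarded as part of the label. Labels over $o$ must satisfy the following condition.

> **(Root)** For each $w\in K$, the colors of $(w,0)$ and $(w,\ell(w))$ are either both zero, or nonzero and distinct.

A label over $o$ is *rejecting* if the set of $w$ for which $(w,0)$ has color $0$ does not belong to $\mathcal A$. Labels over adjacent vertices $v,v'$ are *compatible* if a slot $(w,i)$ at $v$ and a slot $(w,i')$ at $v'$ have the same color whenever $|i-i'|=1$.

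The graph $T$ has two *helper* types $h$ and $h'$. For every label $\alpha$ it has four further types,
$$(u,\alpha),\quad (z_1,\alpha),\quad(z_2,\alpha),\quad(z_3,\alpha).$$
Its edges are as follows.

1. *Helper edges.* There are loops at $h$ and $h'$. The type $h$ is adjacent to every $(u,\alpha)$, and $h'$ is adjacent to every $(z_i,\alpha)$.
2. *Inner edges.* The four types with label $\alpha$ are pairwise adjacent, and $(u,\alpha)$ has a loop.
3. *Port edges.* Suppose that an edge $vv'$ of $\Gamma$ has number $i$ at $v$ and number $j$ at $v'$. Then $(z_i,\alpha)$ is adjacent to $(z_j,\alpha')$ for all compatible labels $\alpha$ over $v$ and $\alpha'$ over $v'$.

Given $\phi:G\to T$, we use the same names in $G$, and speak of $u$-vertices, $z_i$-vertices, port edges, and so on. A $z$-vertex is a $z_i$-vertex for some $i$.

### 5.2 The Local Inequalities

Fix $\phi:G\to T$. The helpers and the $u$-vertices are called *centers*. For each center, the table specifies its *relevant* neighbors, a number $D$, and some *groups* of relevant neighbors with target sizes $j_i$.

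| center | relevant neighbors | $D$ | groups | target sizes |
|---|---|---|---|---|
| $h$ | all | $d$ | the $u$-neighbors | $5$ |
| $h'$ | all | $d$ | the $z$-neighbors | $6$ |
| $u$ | all non-helpers | $4$ | the $z_1$-, $z_2$- and $z_3$-neighbors | $1,1,1$ |

For a center $x$, let $k_i$ be the actual sizes of its groups. Let $\tau(x)$ be the number of edges between its relevant neighbors, not counting edges inside a group. Define
$$\delta(x)=D(D-1)-2\tau(x)+\sum_i\big(j_i^2-(2j_i-1)k_i\big).$$

**Lemma 5.1.** *Suppose that $x$ has exactly $D$ relevant neighbors. Then $\delta(x)\ge0$. Equality holds if and only if every group has its target size and any two relevant neighbors not in a common group are adjacent.*

*Proof.* There are $\binom D2-\sum_i\binom{k_i}2$ pairs of relevant neighbors not in a common group. If $e$ of these pairs are nonadjacent, then substitution gives
$$\delta(x)=2e+\sum_i(k_i-j_i)^2.\qquad\square$$

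We define five integer-valued functions on $V(G)$. Each is zero wherever it is not specified.

- For a helper $x$, let $f_1(x)=\delta(x)$.
- For a $u$-vertex $x$, let $f_2(x)$ be $d-4$ minus its number of helper neighbors. For a $z$-vertex, use $d-5$ in place of $d-4$.
- For a $u$-vertex $x$, let $f_3(x)=\delta(x)$.
- For a $z$-vertex $x$, let $f_4(x)$ be $2$ minus its number of $u$-neighbors.
- For a $z$-vertex $x$, let $f_5(x)$ be $1$ minus its number of port edges.

**Lemma 5.2.** *If $f_1,\dots,f_{i-1}$ vanish at $x$ and at all its neighbors, then $f_i(x)\ge0$.*

*Proof.* For $i=1$ this is Lemma 5.1.

Let $i=2$. Put $s=d-4$ if $x$ is a $u$-vertex, and $s=d-5$ if it is a $z$-vertex. By Lemma 5.1, every helper adjacent to $x$ has exactly $s-1$ helper neighbors. These are adjacent to each other and to $x$. Hence the helper neighbors of $x$ split into disjoint cliques of size $s$. Since $d\ge11$, we have $2s>d$, so there is at most one such clique.

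Let $i=3$. Since $f_2(x)=0$, the vertex $x$ has four relevant neighbors, and Lemma 5.1 applies. We record the equality case.

> **(Clique)** A $u$-vertex with $f_2=f_3=0$ forms a $K_5$ with its four non-helper neighbors. This clique has two $u$-vertices and one $z_i$-vertex for each $i$, all with the same label.

Let $i=4$. The vertex $x$ has five non-helper neighbors. By (Clique), its $u$-neighbors split into adjacent pairs. If there is such a pair, then $x$ also has two $z$-neighbors. There is then no room for a second pair.

Let $i=5$. Now $x$ has a $u$-neighbor, so (Clique) gives four inner edges at $x$. Only one non-helper edge remains. $\square$

A vertex is *defective* if some $f_i$ is nonzero there. Let $b$ be the number of defective vertices. Choose an integer $B$, depending only on $d$, that bounds every $|f_i(x)|$. Define $p_5,p_4,\dots,p_1$ successively, and then $F$, by
$$p_i=1+(B+1)(d+1)\sum_{i'>i}p_{i'},\qquad F=\sum_{i=1}^5p_i\sum_{x}f_i(x).$$

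**Lemma 5.3.** *We have $F\ge b$.*

*Proof.* Let $b_i$ be the number of vertices with $f_i\neq0$. By Lemma 5.2, the function $f_i$ is negative on at most $(d+1)\sum_{i'<i}b_{i'}$ vertices. Therefore
$$\sum_xf_i(x)\ge b_i-(B+1)(d+1)\sum_{i'<i}b_{i'}.$$
Multiplying by $p_i$ and summing gives $F\ge\sum_ib_i\ge b$. $\square$

**Lemma 5.4.** *For every positive integer $P$, one can choose weights and layers on $T$ so that $w(\phi)+\sum_jt_j(\phi)=-PF$ for all $G$ and $\phi$.*

*Proof.* Apart from the terms $\tau(x)$, the quantity $-PF$ is a linear function of the numbers of vertices and edges of each type. This part is given by weights. The sum of $\tau$ over each of the three kinds of centers appears with a positive integer coefficient. It remains to express these three sums by layers.

The sum over $h$-vertices counts a triangle of kind $hhh$ three times, and a triangle of kind $hhu$ twice. Take the loop at $h$ as one layer, and take two copies of the subgraph formed by all edges at $h$. The same construction works for $h'$.

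The sum over $u$-vertices counts triangles of kinds $uuu$, $uuz_i$ and $uz_iz_j$ (with $i\ne j$) three times, twice and once, respectively. For each of the three pairs $\{i,j\}$, take the layer formed by the inner edges among the types of kinds $u,z_i,z_j$. Together these layers give exactly those multiplicities. $\square$

### 5.3 The Scheme

Only the $z$-types have register names. The names of $(z_j,\alpha)$ are the slots that have color $0$ in $\alpha$, where $(w,0)$ and $(w,\ell(w))$ count as the same name. An inner edge between $z$-types links equal names. A port edge links $(w,i)$ to $(w,i')$ whenever both are present and $|i-i'|=1$.

Start with the weights and layers of Lemma 5.4, for an integer $P$ to be chosen later. Then make two changes to the vertex weights.

1. From the weight of each $z$-type, subtract $1/(3\ell(w))$ for each of its register names $(w,i)$.
2. From the weight of $(z_1,\alpha)$, subtract $1/2$ if $\alpha$ is rejecting.

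All registers in a class $Q$ belong to a single word, which we denote by $w_Q$. Let $J$ be the number of $z_1$-vertices with a rejecting label. Then
$$\operatorname{score}(\phi)=-PF-\frac J2+\sum_Q\left(1-\frac{|Q|}{3\ell(w_Q)}\right).\tag{1}$$
The constant in Theorem 4.1 is
$$c=\nu\left(5+\frac{2(d-4)}5+\frac{d-5}2\right).$$

### 5.4 The Lower Bound

Let $Y$ be a covering of degree $N$. By taking disjoint copies we may assume that $10$ divides $N$.

For each $w\in K$, color the points of $Y_o$ as follows. Give color $0$ to the fixed points of $w$, and color each longer cycle of $w$ properly with $1,2,3$.

For $y\in Y_v$ and a slot $(w,i)$ at $v$, there is a unique $x\in Y_o$ whose lift of $w$ visits $y$ at step $i$. Give this slot the color of $x$. This defines a label for $y$. Condition (Root) holds, and adjacent vertices of $Y$ have compatible labels.

We build $G$ and $\phi$ in four steps.

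1. Replace each vertex of $Y$ by a $K_5$ of kinds $u,u,z_1,z_2,z_3$, carrying its label.
2. Replace each edge of $Y$ by the corresponding port edge.
3. Partition the $u$-vertices into sets of five. Join each set completely to a new clique of $d-4$ vertices of type $h$.
4. Partition the $z$-vertices into sets of six. Join each set completely to a new clique of $d-5$ vertices of type $h'$.

The resulting graph is simple and $d$-regular, and it has $cN$ vertices. Every $f_i$ vanishes. Each register class follows the lift of a word $w$ from one of its fixed points, so it has exactly $3\ell(w)$ registers. The number $J$ equals the number of rejected points of $Y_o$. By (1), the score is $-J/2$. Taking the supremum over $Y$ gives
$$\sup_G\operatorname{val}(G)\ge-\frac{1-\theta}{2c}.$$

### 5.5 The Upper Bound

Now let $G$ and $\phi$ be arbitrary. In this subsection, the constant in each $O(b)$ is computable from $d$, $\Gamma$ and the walks. It does not depend on $P$, $G$ or $\phi$.

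**Extracting a covering.** A *block* is a clique of five nondefective vertices of kinds $u,u,z_1,z_2,z_3$. Its vertices share a label, so it lies over a vertex of $\Gamma$.

Distinct blocks are disjoint. Indeed, a $u$-vertex determines its block by (Clique), and a nondefective $z$-vertex has only two $u$-neighbors. Moreover, a non-helper vertex belongs to a block unless there is a defective vertex within distance two of it. Hence only $O(b)$ non-helper vertices lie outside blocks.

A $z$-vertex in a block has $d-5$ helper edges, four edges inside the block, and one port edge. If this port edge ends in another block, we call it a *genuine* edge between the two blocks.

For each edge $vv'$ of $\Gamma$, the genuine edges form a matching between the blocks over $v$ and the blocks over $v'$. It misses only $O(b)$ blocks. Since $\Gamma$ is connected, the numbers of blocks over any two of its vertices differ by $O(b)$.

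Let $N\ge0$ be the largest of these numbers. By adding $O(b)$ dummy vertices and $O(b)$ edges, we complete the blocks and the genuine edges to a covering $Y$ of degree $N$.

**Counting vertices.** There are at most $2\nu N+O(b)$ $u$-vertices and at most $3\nu N+O(b)$ $z$-vertices. A nondefective $h$-vertex has five $u$-neighbors, and a nondefective $u$-vertex has $d-4$ neighbors of type $h$. For $h'$ and $z$, the corresponding numbers are $6$ and $d-5$. Double counting gives
$$n\le cN+O(b).\tag{2}$$

**Counting register classes.** Call $x\in Y_o$ *safe* if it is a block and the lift from $x$ of every $w\in K$ uses only genuine edges. At any fixed step of a fixed walk, the lifts from different points use different edges. Thus only $O(b)$ points are unsafe.

Suppose that $x$ is safe and gives color $0$ to $(w,0)$. By compatibility, the block visited at step $i$ of the lift gives color $0$ to $(w,i)$. The *track* of $(x,w)$ consists of the registers named $(w,i)$ at the three $z$-vertices of this block, for $0\le i<\ell(w)$.

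A track has $3\ell(w)$ registers and lies inside one class. Different tracks are disjoint. A register that is in no track lies outside the blocks, or else at the corresponding step of a lift from an unsafe point. There are only $O(b)$ such registers.

Call the track of $(x,w)$ *false* if $xw\ne x$. In that case its class also contains the registers named $(w,0)$ in the block $xw$, and these are not in the track.

A class containing $k$ tracks contributes at most $1-k$ to the sum in (1). There are three cases.

- If the class is a single track, then this track is not false, and the contribution is $0$.
- If the class is a union of $k\ge2$ tracks, the contribution is at most $-k/2$.
- There are $O(b)$ other classes, and each contributes at most $1-k/2$.

Let $J'$ be the number of false tracks. By (1) and Lemma 5.3,
$$\operatorname{score}(\phi)\le-Pb-\frac{J+J'}2+O(b).\tag{3}$$

**Comparing with the test.** Suppose that a safe point $x$ gives a nonzero color to $(w,0)$. Then $xw$ gives the same color to $(w,\ell(w))$, so (Root) implies $xw\ne x$.

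Consequently, if a safe point has no false track, then its label records exactly which words of $K$ fix it. Every rejected point is therefore unsafe, or has a false track, or has a rejecting label. At least $(1-\theta)N$ points of $Y_o$ are rejected, so
$$(1-\theta)N\le J+J'+O(b).\tag{4}$$

Combining (2), (3) and (4), we obtain a computable integer $C_0$, independent of $P$, such that
$$\operatorname{score}(\phi)\le-\frac{1-\theta}{2c}\,n-(P-C_0)\,b.\tag{5}$$
Set $P=C_0+2d$. Together with Section 5.4, this proves the formula for $\sup_G\operatorname{val}(G)$.

Finally, suppose that $b=0$. Every helper then has a non-helper neighbor, so $G$ contains a block. Hence $G$ contains a triangle. It also contains an $h$-vertex and an $h'$-vertex, which cannot be adjacent. So $G$ is neither $K_{d,d}$ nor $K_{d+1}$. For these two graphs we therefore always have $b\ge1$, and (5) gives $\operatorname{score}(\phi)\le-2d\le -n$. This proves Theorem 4.1. $\square$

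## 6 Proofs of Theorem 4.2 and Theorem 4.3

### 6.1 Rewarding Triangles

Let $X$ be a simple graph with $n$ vertices, maximum degree at most $d$, and $t(X)$ triangles. For independent uniform signs $\sigma_v\in\{\pm1\}$, put
$$I_\varepsilon(X)=\mathbb E\prod_{uv\in E(X)}(1+\varepsilon\sigma_u\sigma_v).$$
The next lemma isolates the first term of the classical high-temperature expansion of the Ising model.

**Lemma 6.1.** *If $0<\varepsilon\le1/(2d)$, then $\big|\varepsilon^{-3}\ln I_\varepsilon(X)-t(X)\big|\le2d^4\varepsilon n$.*

*Proof.* Expanding the product gives $I_\varepsilon(X)=\sum_A\varepsilon^{|A|}$, where $A$ ranges over the edge sets in which all degrees are even. Each such set is a union of edge-disjoint cycles. Hence $I_\varepsilon(X)$ is at most the product of $1+\varepsilon^{|Z|}$ over all cycles $Z$ of $X$. There are at most $nd^\ell$ cycles of length $\ell$, so
$$\ln I_\varepsilon(X)\le\varepsilon^3t(X)+n\sum_{\ell\ge4}(d\varepsilon)^\ell\le\varepsilon^3t(X)+2d^4\varepsilon^4n.$$

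For the lower bound, keep only the unions of vertex-disjoint triangles. Put $y=\varepsilon^3$ and order the triangles. Let $S_j$ be the sum of $y^{|\mathcal F|}$ over all vertex-disjoint families $\mathcal F$ chosen from the first $j$ triangles.

We have $S_j=S_{j-1}+yS'$, where $S'$ is the part of $S_{j-1}$ coming from families disjoint from the $j$th triangle. A triangle meets at most $3d^2$ others, so $S_{j-1}\le(1+y)^{3d^2}S'$. It follows that
$$\ln I_\varepsilon(X)\ge t(X)\ln\!\big(1+y(1+y)^{-3d^2}\big)\ge t(X)\big(y-(3d^2+1)y^2\big).$$
Since $t(X)\le d^2n/6$, this gives the stated lower bound. $\square$

### 6.2 Proof of Theorem 4.2

Because $G$ is $d$-regular, we can move the vertex weights to the edges. To do so, add to the weight of each edge $ab$ of $T$ a $1/d$ fraction of the weights of $a$ and $b$. Write $w(ab)$ for the new weight, and let $L_0$ be a common denominator of these numbers.

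By adding an empty layer if necessary, assume $r\ge1$. Put $\varepsilon=\eta/(2d^4r)$. Given $L$, compute a positive integer $N$ with
$$|N\varepsilon^3/\ln2-L|\le1.$$

The index set $\Omega$ consists of the triples $(a,\xi,\sigma)$ in which:

- $a$ is a type;
- $\xi$ assigns an element of $[2^L]$ to each register name of $a$;
- $\sigma\in\{\pm1\}^{[r]\times[N]}$.

The entry of $W$ at $(a,\xi,\sigma)$ and $(a',\xi',\sigma')$ is zero unless $aa'$ is an edge of $T$ and $\xi,\xi'$ agree on all its links. In that case the entry is
$$2^{Lw(aa')}\prod_{j:\ aa'\in E(T_j)}\ \prod_{i=1}^N(1+\varepsilon\sigma_{j,i}\sigma'_{j,i}).$$
This matrix is symmetric, nonnegative and rational.

For $\phi:G\to T$, let $G_{j,\phi}$ be the spanning subgraph of $G$ formed by the edges mapped into $T_j$. Summing first over the register values and the signs gives
$$Z_W(G)=2^{rNn}\sum_{\phi:G\to T}2^{L(w(\phi)+c(\phi))}\prod_{j=1}^rI_\varepsilon(G_{j,\phi})^N.$$
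By Lemma 6.1 and the choice of $N$,
$$\big|N\log I_\varepsilon(G_{j,\phi})-L\,t_j(\phi)\big|\le\big(\eta L/r+d^2+1\big)n.$$
The sum over $\phi$ has between $1$ and $|V(T)|^n$ terms. The theorem follows with
$$\kappa=rN,\qquad C=r(d^2+1)+\lceil\log|V(T)|\rceil.\qquad\square$$

### 6.3 Proof of Theorem 4.3

Scaling $W$ only changes $\mu$, so we may assume that its entries are integers. Choose a prime $q$ larger than $d$ and larger than every entry, and put $k=4d^2$. We use the standard bilinear form $\langle\cdot,\cdot\rangle$ on $\mathbb F_q^k$.

**Lemma 6.2.** *Let a set $A_e\subseteq\mathbb F_q$ be given for every edge $e$ of $G$, and put $\pi=\prod_e(|A_e|/q)$. Choose the vectors $x_v\in\mathbb F_q^k$ independently and uniformly. Let $p$ be the probability that $\langle x_u,x_v\rangle\in A_{uv}$ for all edges $uv$. Then*
$$2^{-n}\pi\le p\le2^n\pi.$$

*Proof.* We may assume that every $A_e$ is nonempty.

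For the upper bound, let $\chi$ be a nontrivial additive character of $\mathbb F_q$. Every Fourier coefficient of the indicator of $A_e$ has modulus at most $|A_e|/q$. Therefore
$$p\le\pi\sum_{a\in\mathbb F_q^{E(G)}}\Big|\,\mathbb E\,\chi\Big(\sum_{uv}a_{uv}\langle x_u,x_v\rangle\Big)\Big|.$$

Suppose that $a$ is nonzero on exactly $s$ edges. A greedy choice finds, in the graph formed by these edges, an induced matching $u_1v_1,\dots,u_mv_m$ with $m\ge s/(2d^2)$. Averaging over $x_{u_1},\dots,x_{u_m}$ gives zero unless
$$\sum_{v}a_{u_iv}x_v=0\qquad\text{for every }i\in[m].$$
Once all other vectors are fixed, these equations determine $x_{v_1},\dots,x_{v_m}$. The expectation thus has modulus at most $q^{-km}\le q^{-2s}$. Summing over $a$ gives
$$p\le\pi(1+1/q)^{dn/2}\le2^n\pi.$$

For the lower bound, choose the vectors one at a time. We maintain the condition that, in the neighborhood of each vertex, the vectors chosen so far are linearly independent.

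When we reach $v$, the constraints on the edges to earlier vertices $u$ have exactly
$$q^k\prod_u(|A_{uv}|/q)\ \ge\ q^{k-d}$$
solutions $x_v$. To maintain the condition, we must avoid at most $d$ subspaces of dimension at most $d-1$. These contain at most $q^d\le q^{k-d}/2$ vectors. So at least half of the solutions remain at each step, which gives $p\ge2^{-n}\pi$. $\square$

Let $H_0$ have vertex set $\Omega\times\mathbb F_q^k\times[d+1]$. Join $(\omega,x,i)$ to $(\omega',x',i')$ when
$$i\ne i'\qquad\text{and}\qquad\langle x,x'\rangle\in\{0,1,\dots,W_{\omega,\omega'}-1\}.$$
The set on the right is empty when $W_{\omega,\omega'}=0$. The graph $H_0$ is simple.

In a homomorphism $G\to H_0$, the last coordinates form an arbitrary proper $(d+1)$-coloring of $G$. The number of such colorings lies between $1$ and $(d+1)^n$. For each choice of the first coordinates, Lemma 6.2 estimates the number of choices for the second coordinates. Summing these estimates proves the theorem with $\mu=q^{k-d/2}$. $\square$

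## 7 Proofs of Theorem 1.1 and Theorem 1.2

*Proof of Theorem 1.1.* Given $M$, apply Theorem 2.2 and then Theorem 4.1, and put $\gamma=\lambda/(2c)$. The resulting scheme has three properties.

- If $M$ halts, then $\sup_G\operatorname{val}(G)=0$.
- If $M$ does not halt, then $\operatorname{val}(G)\le-\gamma$ for every $G$.
- In both cases, $\operatorname{val}(K_{d,d})\le-\gamma$ and $\operatorname{val}(K_{d+1})\le-\gamma$.

Apply Theorem 4.2 with $\eta=\gamma/4$. Choose a multiple $L$ of $L_0$ so large that
$$\frac{2^{\gamma L/2-2C}}{4d+4}>3d\cdot2^{d+4}R.$$
Apply Theorem 4.3 to the resulting matrix to obtain $H_0$ and $\mu$. Put
$$x=(2d+2)\,\mu\,2^{\kappa+C-3\gamma L/4}.$$

Every $G$ with $\operatorname{val}(G)\le-\gamma$ satisfies $0<\rho(G,H_0)\le x$. This applies to $K_{d,d}$, and homomorphism counts are integers, so $x\ge1$. If $M$ halts, then
$$\Lambda_d(H_0)\ge\frac\mu2\,2^{\kappa-C-\gamma L/4}>3d\cdot2^{d+4}Rx.$$

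Compute an integer $m$ with $2dx\le m\le3dx$, and let $s=2^{(d+1)(d+3)}$. We define $H$ according to $G_0$.

- If $G_0=K_{d,d}$, let $H$ be the disjoint union of $H_0$ and $K_{m,m}$.
- If $G_0=K_{d+1}$, let $H$ be the disjoint union of $H_0$ and $s$ copies of $K_m$.

In either case, a connected graph $G$ with $\operatorname{val}(G)\le-\gamma$ satisfies
$$\hom(G,H)\le2s\,m^n.\tag{6}$$
In particular, both $\rho(K_{d,d},H)$ and $\rho(K_{d+1},H)$ are at most $2^{d+4}m\le3d\cdot2^{d+4}x$. Since $\Lambda_d(H)\ge\Lambda_d(H_0)$, this proves part 2.

For part 1, suppose that $M$ does not halt, and let $G$ be connected.

First let $G_0=K_{d,d}$. If $G$ is bipartite, Theorem 2.3 applies. Otherwise $G$ has no homomorphism to $K_{m,m}$, and
$$\rho(G,H)=\rho(G,H_0)\le m\le\rho(K_{d,d},H).$$

Next let $G_0=K_{d+1}$. If $G\ne K_{d+1}$, then $n\ge d+2$. Since $2s=2^{(d+2)^2}$, inequality (6) gives $\rho(G,H)\le2^{d+2}m$. On the other hand, $m\ge 2d$ implies
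$$\rho(K_{d+1},H)\ge s^{1/(d+1)}(m-d)\ge2^{d+2}m.$$
So $G_0$ is a maximizer in both cases. $\square$

*Proof of Theorem 1.2.* Suppose that an algorithm as in part 1 exists. Given $M$, construct $H$ by Theorem 1.1 with $G_0=K_{d,d}$ and with $R^2$ in place of $R$. Let $\beta=\rho(K_{d,d},H)$, which is an explicit algebraic number.

If $M$ does not halt, the algorithm returns a number at most $R\beta$. If $M$ halts, it returns a number greater than $R\beta$. This decides the halting problem, a contradiction.

If a function $g$ as in part 2 existed, exhaustive search over the graphs with at most $g(H)$ vertices would approximate $\Lambda_d(H)$ within a constant factor. This contradicts part 1. $\square$
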